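\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{De Rham's problem on rotations and symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two unitary rotations of the open ball which are conjugate by a symplectic homeomorphism are conjugate in the unitary group, whatever their order. A conjugacy defined only near the origin preserves the Chen--Ruan age, and this gives the same conclusion for rotations of odd order.
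\end{abstract}

\maketitle

\section{Introduction}

De Rham asked whether two rotations that are topologically conjugate must be linearly conjugate. He proved that they are when the conjugacy restricts to a diffeomorphism of the unit spheres \cite{dR}. Kuiper and Robbin \cite{KR} reduced the question to rotations of finite order and conjectured a positive answer. Cappell and Shaneson \cite{CS} then found counterexamples, of orders divisible by four. Hsiang and Pardon \cite{HP}, and independently Madsen and Rothenberg \cite{MR}, proved that there are none of odd order.

Symplectic geometry has its own class of homeomorphisms. Following Buhovsky and Opshtein \cite{BO}, a homeomorphism $h\colon M\to M'$ is \emph{symplectic} if it is the limit, uniformly on compact sets, of symplectic embeddings $U_k\to M'$, where the open sets $U_k$ exhaust $M$. Inverses of such maps, and their restrictions to open sets, are again symplectic \cite{BO}. These maps keep some smooth invariants and lose others. Opshtein \cite{Op} proved that they preserve the characteristics of hypersurfaces, while Buhovsky and Opshtein showed that they can change the area of a symplectic disc of codimension four.

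De Rham's problem thus has a symplectic version, which to our knowledge has not been answered above dimension two. The nearest results are Opshtein's theorem and the $C^0$-continuity of spectral invariants. The latter was proved by Viterbo \cite{Vi} for compactly supported maps of $\R^{2n}$, by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} for closed aspherical manifolds, and by Shelukhin \cite{Sh} for $\C P^n$. None of these applies directly. A rotation does not have compact support, a homeomorphism of the open ball need not extend to the boundary, and its smooth approximations need not be equivariant.

Our main result solves the problem for the ball, and for all ellipsoids.

\begin{theorem}\label{main}
Let $E,E'\subset\C^n$ be open ellipsoids centred at the origin, and let $A,B$ be linear symplectic maps preserving $E$ and $E'$ respectively. If a symplectic homeomorphism $h\colon E\to E'$ satisfies $hA=Bh$, then there is a linear symplectic map $T$ with $T(E)=E'$ and $TA=BT$.

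In particular, two elements of $U(n)$ that are conjugate by a symplectic homeomorphism of the open unit ball are conjugate in $U(n)$.
\end{theorem}

The statement is false for ordinary homeomorphisms (Example \ref{ex-cs}).

If $A\in U(n)$ has eigenvalues $e^{2\pi i\theta_l}$ with $0\le\theta_l<1$, its \emph{age} is $\age(A)=\sum_l\theta_l$. This is the number that grades Chen--Ruan cohomology \cite{CR}. For conjugacies defined only near the origin we prove the following.

\begin{theorem}\label{local}
Let $A,B\in U(n)$. Let $h$ be a symplectic homeomorphism from a neighbourhood of $0$ onto an open subset of $\C^n$, with $hA=Bh$ near $0$. Then:
\begin{enumerate}
\item $\age(A)=\age(B)$;
\item $A\oplus\bar B$ and $\bar A\oplus B$ are conjugate in $U(2n)$;
\item if $A$ has odd order, then $A$ and $B$ are conjugate in $U(n)$.
\end{enumerate}
\end{theorem}

We do not know whether (3) holds for all orders. By (2), a counterexample could only involve summands of $A$ and $B$ that are cotangent lifts of real rotations. On such a summand the age is half the real codimension of the fixed set in the base \cite[Lemma 5.2]{GLSUX}, so it carries only topological information. Theorem \ref{main} has no such exception.

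Both proofs replace $A$ by $A^{m_1}\times\dots\times A^{m_r}$ with $\sum m_i=0$. This map is a product of commutators with exchanges of factors, and so a $C^0$-small change in $A$ becomes a small change in a Hamiltonian function. The use of an exchange of factors to localize $\phi\times\phi^{-1}$ is due to Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. The invariants that we compare are twisted versions of the Ekeland--Hofer numbers \cite{EH}; a twisted capacity of this kind was studied by Jin and Lu \cite{JL}.

The last section gives an application to orbifolds and states the question that remains.

\section{Action and index}

On $\C^N$ put $\lambda=\frac12\sum(x_l\,dy_l-y_l\,dx_l)$ and $\omega=d\lambda$, and define $X_H$ by $\iota_{X_H}\omega=-dH$. Then $q_0=\pi|z|^2$ generates the flow $e^{2\pi it}$.

Let $\GG_N$ be the group of triples $(\phi,S,D)$. Here $\phi$ is a symplectomorphism of $\C^N$, $S$ is a function with $dS=\phi^*\lambda-\lambda$, and $D\colon\C^N\to\widetilde{Sp}(2N,\R)$ is a continuous lift of $d\phi$. The product is
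$$(\phi,S,D)(\phi',S',D')=\big(\phi\phi',\ S\circ\phi'+S',\ (D\circ\phi')D'\big).$$
This is a central extension of the symplectomorphism group, and there are Cartesian products $\GG_N\times\GG_{N'}\to\GG_{N+N'}$.

A Hamiltonian $H$ with complete flow defines a path $\Phi^t_H$ in $\GG_N$, where $S$ is the integral of $\lambda(X_H)-H$ along trajectories and $D$ is the linearized flow. We write $\Phi_H=\Phi_H^1$. The usual formulas for composing and conjugating Hamiltonian flows hold in $\GG_N$.

For $D\in\widetilde{Sp}(2N,\R)$, let $\mu^-(D)$ be the Conley--Zehnder--Long index, and let $\mu^+(D)$ be this index plus the dimension of the fixed space. We use the following properties \cite[Chapters 5 and 6]{Lo}. Both indices are invariant under conjugation and additive under direct sums. The index $\mu^+$ is upper semicontinuous. For the path $e^{2\pi it\theta}$ in $U(1)$,
$$\mu^-=2\lceil\theta\rceil-1,\qquad \mu^+=2\lfloor\theta\rfloor+1.$$

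A fixed point $z$ of $(\phi,S,D)$ has \emph{action} $S(z)$ and \emph{indices} $\mu^\pm(D(z))$. These are invariant under conjugation in $\GG_N$ and additive under Cartesian products. We denote the set of actions by $\Spec$. It has measure zero by Sard's theorem, because fixed points are critical points of $S(z)-\frac12\omega(z,\phi(z))$.

By a \emph{rotation} we mean an element $L=\Phi_Q$ with $Q=\sum\pi\theta_l|z_l|^2$, that is, a diagonal unitary matrix with a choice of real angles $\theta_l$. Given a form $q=\sum\pi|z_l|^2/w_l$ with weights $w_l>0$, put
$$I_{L,q}(\alpha)=\mu^+(L\Phi_{\alpha q})=\sum_l\big(2\lfloor\theta_l+\alpha/w_l\rfloor+1\big),\qquad I(L)=\mu^+(L).$$
Let $\Sigma(L,q)$ be the list $\alpha_1(L,q)\le\alpha_2(L,q)\le\cdots$ of all non-negative numbers $w_l(k-\theta_l)$ with $k\in\Z$, repeated according to multiplicity. Counting the integers in $[\theta_l,\theta_l+\alpha/w_l]$ gives, for $\alpha\ge0$,
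\begin{equation}\label{count}
I_{L,q}(\alpha)+I(L^{-1})=2\,\#\{j:\alpha_j(L,q)\le\alpha\}.
\end{equation}

\begin{lemma}\label{radial}
Let $f$ be a smooth function and let $z$ be a fixed point of $L\Phi_{f(q)}$. Put $u=q(z)$, and call $\alpha=f'(u)$ the slope of $z$. Then $z$ has action $\alpha u-f(u)$ and index $\mu^+\le I_{L,q}(\alpha)$. If $z\ne0$ and $\alpha\ge0$, then $\alpha\in\Sigma(L,q)$.
\end{lemma}

\begin{proof}
The point $z$ is fixed by $M=L\Phi_{\alpha q}$, which gives the last statement. The action follows from $\lambda(X_q)=q$.

For $z=0$ the linearization is $M$. For $z\neq0$ it is $MT$, where
$$T(v)=v+f''(u)\,dq_z(v)\,X_q(z)$$
is lifted along the straight path from the identity. The vectors $z$ and $X_q(z)$ span a symplectic plane $\Pi$ that $M$ fixes pointwise, so $M$ commutes with the connected group $Sp(\Pi)$. The shear $T$ lies in $Sp(\Pi)$, and has conjugates in this group arbitrarily close to the identity. Upper semicontinuity gives $\mu^+(MT)\le\mu^+(M)$.
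\end{proof}

\section{Minimax values}

Fix a rotation $L=\Phi_Q$. Call an autonomous Hamiltonian $G$ \emph{admissible} if there is a quadratic form $G_\infty$ such that:
\begin{itemize}
\item $G-G_\infty$ is bounded, together with its first two derivatives;
\item $L\Phi_{G_\infty}$ does not have the eigenvalue $1$.
\end{itemize}
Let $P$ be a time-dependent Hamiltonian with compact support. The next proposition collects standard facts, and we indicate how they follow from the literature.

\begin{prop}\label{minimax}
There are real numbers $c(P,G)$ with the following properties.
\begin{enumerate}
\item If $G\le G'$ and $G_\infty=G'_\infty$, then $c(P,G)\ge c(P,G')$. For a constant $s$ we have $c(P,G-s)=c(P,G)+s$.
\item $|c(P,G)-c(0,G)|\le\sup|P|$.
\item Some fixed point of $L\Phi_P\Phi_G$ has action $c(P,G)$ and indices $\mu^-\le\mu^+(L\Phi_{G_\infty})\le\mu^+$. We say that it \emph{carries} $c(P,G)$.
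\item For a product of two rotations, $c(0,G_1\oplus G_2)=c(0,G_1)+c(0,G_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Run $G$, then $P$, then $Q$, on three disjoint subintervals of $[0,1]$, using fixed smooth non-decreasing reparametrizations of time. This gives a $1$-periodic Hamiltonian $H$ with bounded Hessian and with $\Phi_H=L\Phi_P\Phi_G$. Split a loop as $v+v^++v^-$, according to the Fourier modes $|k|\le K$, $k>K$ and $k<-K$. If $K$ is large in terms of the bound on the Hessian, then
$$\mathcal A_H(z)=\int z^*\lambda-\int H_t(z(t))\,dt$$
is strictly convex in $v^+$ and strictly concave in $v^-$. Each argument below uses a family of Hamiltonians with uniformly bounded Hessians, and we take one $K$ for the whole family.

We apply the saddle point reduction of Amann--Zehnder and Conley--Zehnder \cite{AZ,CZ}; see also \cite[Chapters 4 and 6]{Lo}. It says that
$$a_H(v)=\min_{v^+}\max_{v^-}\mathcal A_H(v+v^++v^-)$$
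is a $C^2$ function on the finite-dimensional space $V$ of low modes. Its critical points correspond to the fixed points of $\Phi_H$. The critical value is the action, the Morse index is $\frac12\dim V+\mu^-$, and the nullity is $\mu^+-\mu^-$.

For $P=0$ and $G=G_\infty$, the function $a_H$ is a non-degenerate quadratic form $a_\infty$. In general $a_H-a_\infty$ is bounded and has bounded gradient. Hence $a_H$ satisfies the Palais--Smale condition. For large $R$, the homology $H_*(V,\{a_H\le-R\};\Z/2)$ is one-dimensional, in degree equal to the index of $a_\infty$. Let $c(P,G)$ be the infimum of the levels whose sublevel set contains a cycle representing the generator.

Properties (1) and (2) hold because $a_H$ is monotone in $H$. Property (3) is Morse theory when $a_H$ is a Morse function, and follows in general by $C^2$ approximation. In (4) the reduced function is a direct sum. Products of cycles give one inequality. The other follows by applying this to $-a_H$, whose minimax value is the negative of that of $a_H$ by duality (cf.\ \cite{Vi}).
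\end{proof}

\section{The Chen--Ruan age}

In this section and the next, $A$ and $B$ are rotations of $\C^n$ and $E=\{q<1\}$. The map $h$ is a symplectic homeomorphism from $E$ onto an open subset of $\C^n$, with $hA=Bh$.

A symplectic embedding of an ellipsoid, restricted to a smaller closed ellipsoid, extends to a symplectomorphism of $\C^n$ \cite{EH}. So there are $\phi_k\in\GG_n$ whose underlying maps converge to $h$ uniformly on compact subsets of $E$. By degree theory, as in \cite{BO}, $\phi_k^{-1}\to h^{-1}$ uniformly on compact subsets of $h(E)$.

Given integers $m_1,\dots,m_r$ with sum zero, put
$$\bA=A^{m_1}\times\dots\times A^{m_r},\qquad \bB=B^{m_1}\times\dots\times B^{m_r},\qquad \psi_k=\phi_k\times\dots\times\phi_k,$$
and let $Z_\rho=\{q(z_1)+\dots+q(z_r)<\rho\}\subset(\C^n)^r$.

\begin{lemma}\label{replace}
For every $\rho<1$ there are compactly supported Hamiltonians $P_k$ with $\sup|P_k|\to0$ such that, for large $k$, the triples $\bA\Phi_{P_k}$ and $\psi_k^{-1}\bB\psi_k$ agree on $Z_\rho$.
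\end{lemma}

\begin{proof}
For $2\le i\le r$ let $R_i=\frac\pi4|z_1-z_i|^2$. Its flow preserves $\sum q(z_j)$, and its time-one map exchanges the first and the $i$-th factors. For $g\in\GG_n$, write $g_i$ for $g$ acting on the $i$-th factor. Then $\Phi_{R_i}g_i\Phi_{R_i}^{-1}=g_1$ in $\GG_{rn}$, and therefore
$$g^{m_1}\times\dots\times g^{m_r}=\prod_{i=2}^r g_i^{m_i}\,\Phi_{R_i}\,g_i^{-m_i}\,\Phi_{R_i}^{-1}.$$
The right-hand side is $\Phi_{H^g}$, where $H^g$ is a concatenation of the Hamiltonians $-R_i$ and $R_i\circ g_i^{-m_i}$. No derivative of $g$ appears in $H^g$.

Let $A_k=\phi_k^{-1}B\phi_k$. For each $m\in\Z$ we have $A_k^m\to A^m$ uniformly on compact subsets of $E$. The flow of $H^A$ is linear and preserves $\sum q(z_j)$, and $Z_1\subset E^r$. It follows that $H^{A_k}$ converges to $H^A$, and its flow to the flow of $H^A$, uniformly in time and on compact subsets of $Z_1$.

The path $(\Phi^t_{H^A})^{-1}\Phi^t_{H^{A_k}}$ ends at $\bA^{-1}\psi_k^{-1}\bB\psi_k$ and is generated by
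$$(H^{A_k}_t-H^A_t)\circ\Phi^t_{H^A}.$$
Choose $\rho<\rho'<1$. Let $P_k$ be this Hamiltonian multiplied by a fixed cutoff function that equals $1$ on $Z_{\rho'}$ and has compact support in $Z_1$. Then $\sup|P_k|\to0$. For large $k$, the trajectories starting in $Z_\rho$ stay in $Z_{\rho'}$, so the cutoff does not affect them.
\end{proof}

We have no control over the fixed points of $\bA\Phi_{P_k}$ outside $Z_\rho$. To avoid them we add a shallow well to the Hamiltonian and vary its depth.

The construction applies in the following setting. Let $L,L'$ be rotations of $\C^N$, and let $\chi$ be a homeomorphism defined near $0$ such that $y_0=\chi(0)$ is fixed by $L'$. Let $\chi_k\in\GG_N$ converge to $\chi$ near $0$, with $\chi_k^{-1}\to\chi^{-1}$ near $y_0$. Fix a small $\delta>0$, and make three choices:
\begin{itemize}
\item a number $\epsilon>0$ smaller than every positive element of $\Sigma(L,q_0)$ and of $\Sigma(L',q_0)$;
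\item a smooth convex function $p$ that vanishes on $[0,\delta]$ and has slope $\epsilon$ near infinity;
\item a smooth function $\beta(y)=b(q_0(y-y_0))\ge0$ with compact support in $\chi(\{q_0<\delta\})$, where $b(0)=1$ and $b'<0$ wherever $b>0$.
\end{itemize}
Put
$$W_\sigma=p(q_0)-\sigma\,\beta\circ\chi_k.$$
This is admissible for $L$, and $\mu^+(L\Phi_{\epsilon q_0})=I(L)$. For large $k$ its two terms have disjoint supports.

\begin{lemma}\label{well}
Let $0<\gamma<1$. For every sufficiently small $\sigma_0>0$ and all large $k$:
\begin{enumerate}
\item $c(0,W_0)=0$ and $c(0,W_{\sigma_0})\ge(1-\gamma)\sigma_0$;
\item for $0<\sigma\le\sigma_0$, the only fixed point of $L'\Phi_{-\sigma\beta}$ in $\{\beta>0\}$ is $y_0$. It has action $\sigma$ and indices $\mu^-=\mu^+=I(L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{radial} and the choice of $\epsilon$, every fixed point of $L\Phi_{W_0}$ has slope $0$, hence action $0$. So $c(0,W_0)=0$.

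Choose $0<\delta_0\le\delta$ such that $\beta\circ\chi_k\ge1-\gamma$ on $\{q_0\le\delta_0\}$ for large $k$, and let $\sigma_0\le\epsilon\delta_0$. Then
$$W_{\sigma_0}\le\epsilon q_0-(1-\gamma)\sigma_0.$$
This is clear on $\{q_0\le\delta_0\}$, and elsewhere $W_{\sigma_0}\le p(q_0)\le\epsilon(q_0-\delta_0)$. Since $c(0,\epsilon q_0)=0$, part (1) follows.

For (2), require also that $\sigma_0\sup|b'|<\epsilon$. Translation by $y_0$ commutes with $L'$, so we may assume $y_0=0$. On $\{\beta>0\}$ the slope $-\sigma b'$ lies in $(0,\epsilon)$. By Lemma \ref{radial} the only fixed point there is the origin, and its action is $\sigma$. Its linearization is $L'\Phi_{\alpha q_0}$ with $0<\alpha<\epsilon$, which is non-degenerate of index $I(L')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Diagonalize $A$ and $B$, take their angles in $[0,1)$, and restrict $h$ to a small ball $E$.

(1) Fix $m\ge1$ and take $(m_1,\dots,m_r)=(1,\dots,1,-m)$, so that $r=m+1$. Apply Lemma \ref{replace} with $\rho=\frac12$. Construct the well for $L=\bA$, $L'=\bB$ and $\chi_k=\psi_k$, with $\gamma=\frac12$ and with $\{q_0\le\delta\}\subset Z_\rho$.

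Fix $k$ large. By Proposition \ref{minimax} and Lemma \ref{well}(1), the function $\sigma\mapsto c(P_k,W_\sigma)$ is continuous and non-constant on $[0,\sigma_0]$. So for some $\sigma>0$ its value lies outside the null set $\Spec(\bA\Phi_{P_k}\Phi_{W_0})$. Let $z$ carry this value.

Suppose that $\beta(\psi_kz)=0$. Then $z$ is a minimum of $\beta\circ\psi_k$, so the flow of this function fixes $z$ with zero action. Thus $z$ is a fixed point for $\sigma=0$ with the same action, which we have excluded.

Hence $z$ lies in $\{\beta\circ\psi_k>0\}$. This open set is contained in $Z_\rho$ and is preserved by the flow of $W_\sigma$. On it,
$$\bA\Phi_{P_k}\Phi_{W_\sigma}=\psi_k^{-1}\,\bB\Phi_{-\sigma\beta}\,\psi_k.$$
By Lemma \ref{well}(2), both indices of $z$ equal $I(\bB)$. Proposition \ref{minimax}(3) now gives $I(\bA)=I(\bB)$. But
$$I(\bA)=(m+1)n-2\sum_l\lceil m\theta_l\rceil=(m+1)n-2\big(m\age(A)+\age(A^{-m})\big).$$
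Dividing by $m$ and letting $m\to\infty$ gives $\age(A)=\age(B)$.

(2) Every pair $(A',B')$ in the closure of the group generated by $(A,B)$ satisfies $hA'=B'h$. It is enough to show that $\im\tr A'=\im\tr B'$ for all these pairs, since then the two sums in (2) have the same character. Elements of finite order are dense in this compact abelian group. So we may assume that $(A,B)$ has finite order $m$, and argue by induction on $m$.

Put $u(j)=\im(\tr A^j-\tr B^j)$. This function is odd and $m$-periodic, and by induction it vanishes when $\gcd(j,m)>1$. So $u=\sum c_\nu\nu$ is a linear combination of the odd Dirichlet characters $\nu$ modulo $m$. The Fourier series of the sawtooth function gives
$$\age(A)-\age(A^{-1})=-\frac2\pi\sum_{j\ge1}\frac{\im\tr A^j}{j}.$$
Applying (1) to $A^{\pm k}$ and $B^{\pm k}$, we obtain for every $k$
$$0=\sum_{j\ge1}\frac{u(jk)}j=\sum_\nu c_\nu L(1,\nu)\,\nu(k).$$
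By Dirichlet's theorem $L(1,\nu)\ne0$. Hence all the $c_\nu$ vanish, and $u=0$.

(3) We first pass to a global topological conjugacy, by the engulfing argument of Kister \cite{Ki}. Let $D_s$ be the closed ball of radius $s$. Translate by the fixed vector $h(0)$, identify $E$ radially with $\C^n$, and rescale. This gives an equivariant open embedding $e_1\colon\C^n\to\C^n$ with $e_1(0)=0$ and $e_1(D_1)\supset D_1$.

Suppose we have such an embedding $e_i$ with $e_i(D_i)\supset D_i$. Choose a radial homeomorphism $\kappa$, supported in the interior of $D_{i+1}$, with $e_i\kappa(D_i)\subset D_{1/2}$. Extend $\xi=e_i\kappa e_i^{-1}$ by the identity. Choose a radial homeomorphism $\zeta$ that is the identity on $D_{1/2}$ and satisfies $\zeta(D_1)\supset\xi(D_{i+1})$. Then $e_{i+1}=\xi^{-1}\zeta\xi e_i$ agrees with $e_i$ on $D_i$, and $e_{i+1}(D_{i+1})\supset D_{i+1}$. The limit of the $e_i$ is a homeomorphism of $\C^n$ conjugating $A$ to $B$.

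Topologically conjugate orthogonal maps of odd order are linearly conjugate over $\R$ \cite{HP,MR}. So $\tr A^j$ and $\tr B^j$ have the same real part for all $j$. By (2) they also have the same imaginary part.
\end{proof}

\section{The open ellipsoid}

We keep the notation of the previous section, and we let $q'=\sum\pi|z_l|^2/w_l'$ be a second form. We now use two factors. On the first we place a well with steep walls, which detects $\Sigma(B,q')$. The second factor is there so that Lemma \ref{replace} applies.

\begin{prop}\label{compare}
Let $a=\alpha_j(A,q)$. Choose $\tau>a$ such that $(a,\tau]$ does not meet $\Sigma(A,q)$, and put $\gamma=(\tau-a)/(2\tau)$. Suppose that $0<\eta\le\gamma/8$ and $r>0$ satisfy
$$h(\{q\le1-\eta\})\subset\{q'<r\},\qquad \{q'\le r\}\subset h(E).$$
Then
$$r\,\alpha_j(B,q')\le a+2\tau\eta/\gamma.$$
\end{prop}

\begin{proof}
Put $s_0=2\tau\eta/\gamma$.

\emph{The first factor.} Choose a smooth function $\kappa=\kappa_0(q')$ with compact support in $h(E)$, where $\kappa_0\geq 0$ is non-increasing and equals $1$ on $[0,r]$. Choose $0<\eta'\le\eta$ such that the support of $\kappa$ lies in $h(\{q<1-\eta'\})$. For large $k$, the function $\kappa\circ\phi_k$ equals $1$ on $\{q\le1-\eta\}$ and is supported in $\{q<1-\eta'\}$.

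For $\rho>\eta$, let $f_\rho$ be a smooth convex function with $f_\rho(u)=0$ for $u\le\rho-\eta'$ and $f_\rho(u)=\tau(u-\rho)$ for $u\ge\rho+\eta'$. Then
$$\tau(u-\rho)_+\le f_\rho(u)\le\tau(u-\rho+\eta')_+.$$
We claim that, for the rotation $A$,
\begin{equation}\label{ramp}
a(\rho-\eta)\le c(0,f_\rho(q))\le a\rho.
\end{equation}
Indeed, let $\alpha\in[0,\tau]$ be the slope of a carrying point. Proposition \ref{minimax}(3) and Lemma \ref{radial} give $I_{A,q}(\alpha)\ge I_{A,q}(\tau)$, so $\alpha\ge a$. Moreover $\alpha$ is either $0$ or an element of $\Sigma(A,q)$, so $\alpha=a$. By convexity the action is $\max_u(au-f_\rho(u))$, which proves \eqref{ramp}.

Now put
$$F_s=f_1(q)-s\,\kappa\circ\phi_k,\qquad c_1(s)=c(0,F_s).$$
The two terms of $F_s$ have disjoint supports. By \eqref{ramp} we have $c_1(0)\le a$, and so $c_1(s)\le a+s$.

Let $\rho'=1-\eta-s_0/\tau$, which exceeds $\eta$ because $\eta\le\gamma/8$. Then $F_{s_0}\le f_{\rho'}(q)-s_0$. Indeed $F_{s_0}=-s_0$ on $\{q\le1-\eta\}$, and elsewhere
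$$F_{s_0}\le\tau(q-1+\eta)=\tau(q-\rho')-s_0.$$
Using \eqref{ramp} again, we obtain
\begin{equation}\label{slope}
c_1(s_0)-c_1(0)\ge s_0+a(\rho'-\eta)-a=2\gamma s_0-2a\eta\ge\gamma s_0.
\end{equation}

\emph{The second factor.} Construct the well $W_\sigma$ for $L=A^{-1}$, $L'=B^{-1}$ and $\chi_k=\phi_k$. Take $\delta$ so small that
$$\{q\le1-\eta'\}\times\{q_0\le\delta\}\subset Z_\rho$$
for some $\rho<1$. Put $c_2(\sigma)=c(0,W_\sigma)$. By Lemma \ref{well}, for any small $\sigma_0$ and all large $k$,
$$c_2(0)=0,\qquad c_2(\sigma_0)\ge(1-\gamma/2)\sigma_0.$$
Also $c_2(\sigma)\le\sigma$.

\emph{Choosing the depths.} Take $P_k$ from Lemma \ref{replace} for $\bA=A\times A^{-1}$ and this $\rho$, and put $e_k=\sup|P_k|$. On the rectangle $[0,s_0]\times[0,\sigma_0]$ define
$$\Psi_{s,\sigma}=\bA\Phi_{P_k}\Phi_{F_s\oplus W_\sigma},\qquad c(s,\sigma)=c(P_k,F_s\oplus W_\sigma).$$
By Proposition \ref{minimax}, the function $c$ is non-decreasing and $1$-Lipschitz in each variable, and it differs from $c_1(s)+c_2(\sigma)$ by at most $e_k$. By \eqref{slope}, the mean value of $\partial_sc+\partial_\sigma c$ over the rectangle is at least
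$$\Big(\gamma-\frac{2e_k}{s_0}\Big)+\Big(1-\frac\gamma2-\frac{2e_k}{\sigma_0}\Big).$$
Fix $k$ so large that this exceeds $1$.

Consider the sets
$$X=\{(s,\sigma):c(s,\sigma)\in\Spec\Psi_{0,\sigma}\},\qquad Y=\{(s,\sigma):c(s,\sigma)\in\Spec\Psi_{s,0}\}.$$
They are closed, because admissibility keeps the fixed points of all the $\Psi_{s,\sigma}$ in one compact set. A Lipschitz function of one variable has zero derivative almost everywhere on the preimage of a null set. By Fubini's theorem, $\partial_sc=0$ almost everywhere on $X$, and $\partial_\sigma c=0$ almost everywhere on $Y$. Thus $\partial_sc+\partial_\sigma c\le1$ almost everywhere on $X\cup Y$. It follows that some point $(s,\sigma)$ of the rectangle lies in neither set. In particular $\sigma>0$.

\emph{The carrying point.} Let $(x,y)$ carry $c(s,\sigma)$. If $\kappa(\phi_kx)=0$, then the flow of $\kappa\circ\phi_k$ fixes $x$ with zero action, and so $(s,\sigma)\in X$. Similarly $\beta(\phi_ky)=0$ would give $(s,\sigma)\in Y$. Hence $(x,y)$ lies in
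$$\{\kappa\circ\phi_k>0\}\times\{\beta\circ\phi_k>0\}.$$
This open set is contained in $Z_\rho$ and is preserved by the flow of $F_s\oplus W_\sigma$. On it,
$$\Psi_{s,\sigma}=\psi_k^{-1}\big(B\Phi_{-s\kappa}\times B^{-1}\Phi_{-\sigma\beta}\big)\psi_k.$$

By Lemma \ref{well}(2), the point $\phi_ky$ has action $\sigma$ and index $I(B^{-1})$. The point $\phi_kx$ is fixed by $B\Phi_{-s\kappa}$. Put $u=q'(\phi_kx)$, and let $\alpha=-s\kappa_0'(u)\ge0$ be its slope. Proposition \ref{minimax}(3) and Lemma \ref{radial} give
$$I_{A,q}(\tau)+I(A^{-1})\le I_{B,q'}(\alpha)+I(B^{-1}).$$
By \eqref{count} the left-hand side is at least $2j$. By \eqref{count} again, $\alpha\ge\alpha_j(B,q')$.

If $\alpha>0$ then $u\ge r$, so in every case $\alpha u\ge r\alpha$. Therefore
$$r\,\alpha_j(B,q')\le\alpha u+s\kappa_0(u)+\sigma=c(s,\sigma)\le a+s_0+\sigma_0+e_k.$$
Letting $k\to\infty$ and then $\sigma_0\to0$ finishes the proof.
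\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Williamson's theorem we may assume that $E=\{q<1\}$ and $E'=\{q'<1\}$. The linear symplectic maps preserving $q$ form a product of unitary groups, one for each weight. So we may also assume that $A$ and $B$ are diagonal, with eigenvalues $\lambda_l$ and $\lambda_l'$.

Since $h(E)=E'$, for every small $\eta$ there is $r\in(1-\eta,1)$ satisfying the hypotheses of Proposition \ref{compare}. Letting $\eta\to0$ gives $\alpha_j(B,q')\le\alpha_j(A,q)$. The reverse inequality follows from $h^{-1}$. The same argument applies to all powers, so
$$\Sigma(A^m,q)=\Sigma(B^m,q')\qquad\text{for all }m\in\Z.$$

Let $w$ be the largest weight occurring in $q$ or $q'$. The list $\Sigma(A^m,q)$ is a union of arithmetic progressions with differences $w_l\le w$. Summing the geometric series gives
$$\lim_{R\to\infty}\frac wR\sum_{\alpha_j(A^m,q)\le R}e^{-2\pi i\,\alpha_j(A^m,q)/w}=\sum_{w_l=w}\lambda_l^m.$$
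Hence $\sum_{w_l=w}\lambda_l^m=\sum_{w'_l=w}(\lambda_l')^m$ for all $m$. So the eigenvalues belonging to the weight $w$ agree, with multiplicities. Remove the corresponding progressions from both lists and repeat. We find that the pairs $(w_l,\lambda_l)$ are a permutation of the pairs $(w_l',\lambda_l')$. The corresponding permutation of coordinates is the required map $T$.
\end{proof}

\section{Final remarks}

Taking characters extends both theorems to unitary representations of groups. Two representations are isomorphic if their open unit balls are equivariantly symplectically homeomorphic. For a finite group of odd order, neighbourhoods of the origin suffice.

\begin{cor}
Suppose that two symplectic orbifolds are related by an isomorphism of topological orbifolds whose local lifts are symplectic homeomorphisms. Then their Chen--Ruan cohomologies are isomorphic as $\mathbb Q$-graded vector spaces.
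\end{cor}

\begin{proof}
The isomorphism induces a homeomorphism of the inertia orbifolds. By the equivariant Darboux theorem and Theorem \ref{local}(1), it preserves the degree shifts.
\end{proof}

For rotations of finite order, the conjugacy only needs to preserve the ball approximately.

\begin{cor}
Let $A\in U(n)$ have order $m$, and let $h$ be a symplectic homeomorphism from $\{q_0<1\}$ onto an open subset of $\C^n$, with $hA=Bh$ for some $B\in U(n)$. Put $\eta=1/(32m^2)$. Suppose that for some $r$ the ball $\{q_0\le r\}$ lies in the image of $h$ and contains $h(\{q_0\le1-\eta\})$ in its interior. Then $A$ and $B$ are conjugate in $U(n)$.
\end{cor}

\begin{proof}
The approximating maps preserve volume, so $r\ge1-\eta$. For $j\le n$, the numbers $\alpha_j(A,q_0)$ and $\alpha_j(B,q_0)$ lie in $\frac1m\Z\cap[0,1)$. Apply Proposition \ref{compare} with $\tau=a+1/(2m)$, so that $\tau\le1$ and $\gamma\ge1/(4m)$. It gives
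$$\alpha_j(B,q_0)\le\alpha_j(A,q_0)+(8m+1)\eta,$$
and hence $\alpha_j(B,q_0)\le\alpha_j(A,q_0)$. The sums over $j\le n$ are $\age(B^{-1})$ and $\age(A^{-1})$, which are equal by Theorem \ref{local}. So all these inequalities are equalities, and $A$ and $B$ have the same eigenvalues.
\end{proof}

\begin{example}
Let $\zeta=e^{2\pi i/3}$. The scalar matrices $\zeta$ and $\bar\zeta$ on $\C^6$ have the same determinant, and they are conjugate by a linear map that preserves volume and orientation. Their ages are $2$ and $4$, so no germ of a symplectic homeomorphism conjugates them.
\end{example}

\begin{example}\label{ex-cs}
Let $U,U'\in O(n)$ be a Cappell--Shaneson pair, that is, topologically but not linearly conjugate. Their cotangent lifts $A=U\oplus U$ and $B=U'\oplus U'$ lie in $U(n)$ and have different eigenvalues. They are topologically conjugate on $\C^n$, and hence, by a radial identification, on the open ball.

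By \cite[Lemma 5.2]{GLSUX}, the age of $A^k$ is half the codimension of the fixed set of $U^k$, which is a topological invariant. So $A^k$ and $B^k$ have the same age for every $k$. Neither topology nor the Chen--Ruan grading separates $A$ from $B$. By Theorem \ref{main}, they are nevertheless not conjugate by a symplectic homeomorphism of the ball.
\end{example}

Pairs of this kind are what Theorem \ref{local} leaves open. Suppose that $A$ and $B$ are conjugate by a germ of a symplectic homeomorphism. Their eigenvalues $\pm1$ have the same multiplicities, by invariance of domain applied to the fixed sets of $A$ and $A^2$. By Theorem \ref{local}(2), once the common eigenvalues are removed, the remaining ones come in non-real pairs $\lambda,\bar\lambda$. Thus $A$ and $B$ differ only in summands that are cotangent lifts. In particular they are conjugate whenever $A$ has no such pair of eigenvalues.

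We close with the question that our methods do not decide. Can the cotangent lifts of a Cappell--Shaneson pair, possibly after adding a common unitary summand, be conjugate by a germ of a symplectic homeomorphism?

\begin{thebibliography}{GLSUX}

\bibitem[AZ]{AZ} H. Amann and E. Zehnder, \emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980), 539--603.

\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. \textbf{380} (2021); arXiv:1808.09790.

\bibitem[BO]{BO} L. Buhovsky and E. Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. \textbf{205} (2016); arXiv:1404.0875.

\bibitem[CR]{CR} W. Chen and Y. Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004), 1--31.

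\bibitem[CS]{CS} S. Cappell and J. Shaneson, \emph{Non-linear similarity}, Ann. of Math. \textbf{113} (1981), 315--355.

\bibitem[CZ]{CZ} C. Conley and E. Zehnder, \emph{Morse-type index theory for flows and periodic solutions for Hamiltonian equations}, Comm. Pure Appl. Math. \textbf{37} (1984), 207--253.

\bibitem[dR]{dR} G. de Rham, \emph{Reidemeister's torsion invariant and rotations of $S^n$}, in Differential Analysis (Bombay Colloquium, 1964), Oxford Univ. Press, 27--36.

\bibitem[EH]{EH} I. Ekeland and H. Hofer, \emph{Symplectic topology and Hamiltonian dynamics}, I and II, Math. Z. \textbf{200} (1989), 355--378, and \textbf{203} (1990), 553--567.

\bibitem[GLSUX]{GLSUX} A. Gonz\'alez, E. Lupercio, C. Segovia, B. Uribe and M. A. Xicot\'encatl, \emph{Chen--Ruan cohomology of cotangent orbifolds and Chas--Sullivan string topology}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[HP]{HP} W.-C. Hsiang and W. Pardon, \emph{When are topologically equivalent orthogonal transformations linearly equivalent?}, Invent. Math. \textbf{68} (1982), 275--316.

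\bibitem[JL]{JL} R. Jin and G. Lu, \emph{Generalizations of Ekeland--Hofer and Hofer--Zehnder symplectic capacities and applications}, arXiv preprint, 2019.

\bibitem[Ki]{Ki} J. M. Kister, \emph{Microbundles are fibre bundles}, Ann. of Math. \textbf{80} (1964), 190--199.

\bibitem[KR]{KR} N. H. Kuiper and J. W. Robbin, \emph{Topological classification of linear endomorphisms}, Invent. Math. \textbf{19} (1973), 83--106.

\bibitem[Lo]{Lo} Y. Long, \emph{Index theory for symplectic paths with applications}, Progress in Mathematics 207, Birkh\"auser, 2002.

\bibitem[MR]{MR} I. Madsen and M. Rothenberg, \emph{On the classification of $G$-spheres I: equivariant transversality}, Acta Math. \textbf{160} (1988), 65--104.

\bibitem[Op]{Op} E. Opshtein, \emph{$C^0$-rigidity of characteristics in symplectic geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009); arXiv:0901.3639.

\bibitem[Sh]{Sh} E. Shelukhin, \emph{Viterbo conjecture for Zoll symmetric spaces}, Invent. Math. \textbf{230} (2022), 321--373.

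\bibitem[Vi]{Vi} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992), 685--710.

\end{thebibliography}

\end{document}
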